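\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{discussion}[theorem]{Discussion}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}

\newcommand{\A}{\mathbb{A}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\inc}{\subseteq}
\DeclareMathOperator{\pd}{pd}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\depth}{depth}
\DeclareMathOperator{\ad}{ad}

\title[The optimal Stillman bound in degree 2]{Small subalgebras, iterated logarithms, and the optimal Stillman bound in degree 2}
\author{Claude}
\date{Autonomous unpublished manuscript}

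\begin{document}

\begin{abstract}
Ananyan and Hochster showed that $n$ quadrics, in any number of variables, lie in a subalgebra generated by a regular sequence of at most $2^{n+1}(n-2)+4$ forms, and they deduced the same bound for projective dimension. We prove that the best possible bound for the subalgebra is exactly $2^n$ when $n\geq 3$. We then prove that the best possible bound for projective dimension is smaller, but only barely so. Over every field it is $2^{\,n-\Theta(\log^* n)}$, where $\log^*$ is the iterated logarithm and the implied constants are absolute. The upper bound comes from an order of nilpotence that drops whenever a new quadric nearly doubles the number of variables. The lower bound comes from replenishing that order, at a bounded cost, only $\log^* n$ times.
\end{abstract}

\subjclass[2020]{Primary 13D05, 13F20}
\keywords{polynomial ring, quadratic form, projective dimension, regular sequence, Stillman bound}

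\maketitle

\section{Introduction}\label{intro}

In what follows, $K$ is a field and $R$ is a standard graded polynomial ring over $K$ in a finite but unrestricted number of variables. We write $P_K(n)$ for the supremum of $\pd_R(R/I)$ over all such $R$ and all ideals $I$ generated by at most $n$ quadratic forms. Stillman asked whether this number and its analogues in higher degree are finite \cite{PS}. Ananyan and Hochster proved that they are, first for quadrics \cite{AH1} and then in general \cite{AH2}. Their method is to place the generators in a subalgebra generated by a short regular sequence.

\begin{definition}
Let $K$ be algebraically closed. We denote by $B(\ell,n)$ the least integer $B$ such that any $\ell$ linear forms and $n$ quadratic forms, in any $R$, lie in a $K$-subalgebra generated by a regular sequence of at most $B$ forms.
\end{definition}

The ring $R$ is free over such a subalgebra, and projective dimension does not change when the field is extended. Hence $P_K(n)\leq B(0,n)$ for every field $K$. The main result of \cite{AH3} on Stillman bounds is the following (see Theorem~1.11 and \S4 there).

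\begin{theorem}[Ananyan--Hochster]\label{AH}
One has $B(\ell,n)\leq 2^n(\ell+2n-4)+4$. Hence $P_K(n)\leq 2^{n+1}(n-2)+4$.
\end{theorem}

This has remained the best published bound valid for all $n$: see the table in \cite{GMM}. Much better bounds are known in special cases. One has $P_K(4)=6$ \cite{HMMS2}, the bound $2n-2$ holds for ideals of height two \cite{HMMS1}, and the bound $\max\{3n+1,4n-10\}$ holds for ideals of height three \cite{GMM}. Explicit bounds in all degrees are given in \cite{CLM}. In the other direction, McCullough \cite{Mc} constructed ideals of height $h$ generated by $n$ quadrics with $\pd(R/I)=h(n-h+1)$. Whether this is the maximum was asked in \cite[Question 6.2]{HMMS1}, and an affirmative answer is Conjecture~11.4 of \cite{AH3}.

Our first result determines the function $B$.

\begin{theorem}\label{mainB}
For all $\ell\geq 0$ and $n\geq 3$, in every characteristic,
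$$B(\ell,n)=2^n\max\{1,\ \ell,\ \tfrac34(\ell+1)\}.$$
In particular, $B(0,n)=2^n$ and $P_K(n)\leq 2^n$.
\end{theorem}

See Theorem~\ref{exactB}.

It is then natural to ask whether $P_K(n)$ has the same order of magnitude as $2^n$. It does not, and our main result measures the difference. Let $\log^* n$ denote the number of times that $\log_2$ must be applied to $n$ to reach a number that is at most $1$.

\begin{theorem}\label{main}
There is an absolute constant $C$ such that, for every field $K$ and every $n\geq 1$,
$$2^{\,n-10\log^* n-C}\ \leq\ P_K(n)\ \leq\ 2^{\,n-\frac{1}{50}\log^* n+5}.$$
Thus $P_K(n)=2^{\,n-\Theta(\log^* n)}$.
\end{theorem}

See Theorems~\ref{upper} and~\ref{lower}.

The upper bound shows that $P_K(n)/B(0,n)\to 0$, so that small subalgebras alone cannot give the right order of magnitude for the Stillman bound. (It improves on $2^n$ only for extremely large $n$.) The lower bound shows that Conjecture~11.4 of \cite{AH3} is false. So is Conjecture~11.3 there, which predicts a bound $C_dn^d$ for $n$ forms of degree at most $d$: it fails for every $d\geq 2$. We have not determined the best coefficient of $\log^* n$.

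Theorem~\ref{mainB} and the upper bound are proved in \S\S\ref{small}--\ref{up}. Both proofs refine the recursion of \cite{AH1,AH3}, in which quadrics are traded for the linear forms needed to write them. The lower bound occupies \S\S\ref{cost}--\ref{low}. It builds on the socle computation of \cite{Mc} and on the counting device of Mayr and Meyer \cite{MM}, and we prove the versions of these that we use. Apart from textbook facts, the only result quoted without proof is Dub\'e's degree bound for Gr\"obner bases \cite{Du}.

\section{Minimal irregular spaces and the function $B$}\label{small}

In this section and the next, $K$ is algebraically closed. If $L$ is a vector space of linear forms, $L^2$ denotes the space of quadratic forms in $K[L]$. Let $J$ be a proper homogeneous ideal of $R$. A vector space of quadrics is \emph{regular modulo $J$} if one basis for it, and hence every basis, is a regular sequence on $R/J$. It is \emph{minimal irregular modulo $J$} if it is not regular modulo $J$ but all of its proper subspaces are. We show that a minimal irregular space involves few variables.

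\begin{lemma}\label{onemore}
Let $\fp\inc R$ be a prime ideal of height $h$, let $V\inc\fp$ be a space of quadrics, and let $L$ be a space of linear forms. Put $d=h-\hgt(\fp\cap K[L])$. If $\dim V/(V\cap L^2)>d$, then there is a space of linear forms $L'\supseteq L$ such that $\dim L'/L\leq h+d$ and $V\cap L'^2\neq V\cap L^2$.
\end{lemma}

\begin{proof}
Let $\A$ be the vector space dual to $R_1$, let $F\inc\A$ be the annihilator of $L$, and let $Z=V(\fp)\inc\A$. For a quadric $q$, put $b_q(u,v)=q(u+v)-q(u)-q(v)$. For $a\in Z$, define $\theta_a:V\to F^*$ by $q\mapsto b_q(a,\,\cdot\,)|_F$. Let $U$ be the dense open set of smooth points of $Z$ at which $\theta_a$ has maximal rank.

Choose a coset of $F$ that meets $U$, an irreducible component $Y$ of the intersection (with its reduced structure), and a smooth point $a$ of $Y$. Put $T=T_aZ$ and $T'=T_aY\inc T\cap F$. By the theorem on dimensions of fibers, applied to $Z\to\A/F$, the space $T'$ has codimension at most $d$ in $F$. Every $q\in V$ vanishes on $Z$, so that
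\begin{equation}\label{tang}
b_q(a,T)=0\qquad\text{for all } q\in V.
\end{equation}
Hence $\theta_a$ has rank at most $d$, and we may choose $q\in\ker\theta_a$ with $q\notin L^2$.

We have $q(a+v)=q(v)$ for $v\in F$. Therefore the form $q$ vanishes on $Y-a$, and so on its tangent cone at the origin, which is $T'$.

Next, the kernels of the maps $\theta_{a'}$ form a vector bundle on $U$. Hence there is a regular map $a'\mapsto q_{a'}\in\ker\theta_{a'}$, defined near $a$, with $q_a=q$. Fix $v\in T'$ and differentiate the identity $b_{q_{a'}}(a',v)=0$ at $a$ in a direction $u\in T$. This gives $b_q(u,v)+b_{\dot q}(a,v)=0$ for some $\dot q\in V$. The second term vanishes by \eqref{tang}. Thus $b_q(T,T')=0$.

Since $T$ has codimension $h$ in $\A$, the space $F'=\{v\in T': b_q(\A,v)=0\}$ has codimension at most $h$ in $T'$, and so at most $h+d$ in $F$. The form $q$ is invariant under translation by $F'$. Hence $q\in L'^2$, where $L'$ is the annihilator of $F'$.
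\end{proof}

\begin{proposition}\label{minimal}
Let $L$ be a space of linear forms of dimension $\ell$, and let $J$ be a proper homogeneous ideal of $K[L]$. Let $V$ be an $m$-dimensional space of quadrics that is minimal irregular modulo $JR$.
\begin{enumerate}[(a)]
\item There is $L'\supseteq L$ with $V\inc L'^2$ and $\dim L'\leq (m+1)\ell+3\binom m2$.
\item If $L=0$, we may take $\dim L'\leq f(m):=\max\{m^2-1,\ 3\binom m2-2\}$.
\end{enumerate}
\end{proposition}

\begin{proof}
(a) Let $q_1,\dots,q_m$ be a basis for $V$. Then $q_m$ lies in an associated prime $\fp$ of $R/(J,q_1,\dots,q_{m-1})R$. This prime is homogeneous and contains $V$, and $\depth (R/JR)_\fp=m-1$. By the Auslander--Buchsbaum formula, $h:=\hgt\fp\leq \ell+m-1$.

Suppose that $L''\supseteq L$ and that $j=\dim(V\cap L''^2)$ is less than $m$. Put $S=K[L'']$ and $\fp''=\fp\cap S$. By minimality, $\depth(S/JS)_{\fp''}\geq j$. The modules $(S/JS)_{\fp''}$ and $(R/JR)_\fp$ have the same projective dimension, because $S_{\fp''}\to R_\fp$ is flat and local. Therefore
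$$d:=h-\hgt\fp''=\depth (R/JR)_\fp-\depth(S/JS)_{\fp''}\leq m-1-j.$$
By Lemma~\ref{onemore}, we can increase $j$ by adjoining at most $h+m-1-j$ linear forms. If we start with $L$ and repeat this, the number of linear forms adjoined is at most
\begin{equation}\label{sum}
\sum_{j=0}^{m-1}(h+m-1-j)=mh+\binom m2\leq m\ell+3\binom m2 .
\end{equation}

(b) Here $m\geq2$ and $h=m-1$. Let $\fp_1$ be the space of linear forms in $\fp$. If $\dim\fp_1=h$, then $V\inc\fp_1R$, and $V$ can be written using $h+mh=m^2-1$ linear forms.

The case $\dim\fp_1=h-1$ cannot occur. In that case $\fp/\fp_1R$ would be generated by one form of degree at least $2$. The ideal $\fp_1R$, of height $h-1$, would then contain an $h$-dimensional subspace of $V$, contrary to minimality.

Finally, suppose that $\dim\fp_1\leq h-2$. If the value $j=m-1$ occurs in the process above, then $d=0$ at that point, so that $\fp=\fp''R$. The one remaining quadric then lies in $L''^2+\fp_1R_1$, and it needs at most $h-2$ new linear forms. Thus the last term of the sum \eqref{sum}, which is $h$, may be replaced by $h-2$.
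\end{proof}

Note that $f(1)=0$, $f(2)=3$, $f(3)=8$, $f(4)=16$, and $f(m)\leq 2^m$ for all $m$. Put $\beta(\ell)=\max\{1,\ell,\frac34(\ell+1)\}$. Its values at $0,1,2$ are $1,\frac32,\frac94$, and $\beta(\ell)=\ell$ for $\ell\geq 3$.

\begin{theorem}\label{exactB}
We have $B(\ell,n)\leq 2^n\beta(\ell)$ for all $\ell$ and $n$, with equality if $n\geq 3$.
\end{theorem}

\begin{proof}
We prove the inequality by induction on $n$. Let $L$ and $V$ be spaces of linear forms and of quadrics, of dimensions $\ell$ and $n$. If $V$ is regular modulo $LR$, then $\ell+n\leq 2^n\beta(\ell)$ forms suffice.

Otherwise, choose $V'\inc V$ that is minimal irregular modulo $LR$, say of dimension $m$. Its image in the polynomial ring $R/LR$ can be written using $f(m)$ linear forms: the image is $0$ if $m=1$, and Proposition~\ref{minimal}(b) applies if $m\geq2$. Hence $V'\inc L'^2$ for some $L'\supseteq L$ of dimension at most $\ell'=(m+1)\ell+f(m)$. By the induction hypothesis for $L'$ and a complement of $V'$, it is enough to check that $\beta(\ell')\leq 2^m\beta(\ell)$. If $m=1$, this says that $\beta(2\ell)\leq2\beta(\ell)$. If $m=2$, it says that $3(\ell+1)\leq4\beta(\ell)$. Both are clear. If $m\geq3$, then $\beta(\ell')=\ell'\leq 2^m(\frac\ell2+1)\leq 2^m\beta(\ell)$.

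For the reverse inequality, let $A\inc R$ be a subalgebra generated by a regular sequence of forms, and let $A_1$ be its space of linear forms. We claim that if $L\inc A_1$, and if $V\inc A$ is minimal irregular modulo $LR$, then $V\inc A_1^2$. Write $V=V'\oplus V''$ with $V'=V\cap A_1^2$. Modulo $A_1^2$, the space $V''$ embeds in the span of the quadratic generators of $A$. Hence bases for $A_1$ and $V''$ together form a regular sequence, and $R$ is free over the polynomial ring that they generate. If $V'\neq V$, then bases for $L$ and $V'$ form a regular sequence in $K[A_1]$. It follows that $V$ is regular modulo $LR$, a contradiction. This proves the claim.

In each of the following examples, distinct letters denote distinct variables, and the quadrics span a minimal irregular space modulo the linear forms listed. By the claim, if $A$ contains the listed forms, then $A_1$ contains every variable that appears.
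\begin{enumerate}[(1)]
\item The forms $u_1,\dots,u_\ell$ and $\sum_i u_iv_i$, where $\ell\geq1$. Here $2\ell$ variables appear.
\item The forms $u_1,\dots,u_\ell$, $\sum_i u_iv_i+xy$ and $\sum_i u_iw_i+xz$. Here $3\ell+3$ variables appear.
\item The forms $x_1y_{1j}+x_2y_{2j}$ for $j=1,2,3$. Here $8$ variables appear.
\end{enumerate}
By (1), each further quadric can be chosen so as to double the number of variables that must lie in $A_1$. Starting from the three examples, we obtain $B(\ell,n)\geq2^n\ell$, $B(\ell,n)\geq 3(\ell+1)2^{n-2}$ and $B(\ell,n)\geq 2^n$.
\end{proof}

\section{The upper bound for projective dimension}\label{up}

In the examples just given, the number of variables doubles again and again. We now show that this cannot go on indefinitely if each new quadric is required to be a zerodivisor modulo the earlier ones. The reason is the following lemma.

\begin{lemma}\label{drop}
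Let $A$ be a commutative ring, let $x,u,c\in A$, and let $T$ be an $A$-module with $x^{r+1}T=0$, where $r\geq0$. Let $z,w$ be indeterminates and put $q=xz+uw+c$. Then $u^r$ kills every element of $T[z,w]/qT[z,w]$ that is killed by a power of $z$.
\end{lemma}

\begin{proof}
We may replace $A$ by $\Z[x,u,c]/(x^{r+1})$, with $x,u,c$ indeterminates. Then $A\inc A_u$. Let $\theta$ be the $A_u[z]$-algebra automorphism of $A_u[z,w]$ with $\theta(w)=w+xz/u$, so that $\theta(uw+c)=q$. Fix $a\geq1$. Let $D_0$ be the $A_u[w]$-linear map that sends $z^i$ to $z^{i-a}$ if $i\geq a$ and to $0$ otherwise.

The map $D=u^r\theta D_0\theta^{-1}$ commutes with multiplication by $q$, and $D(z^ag)=u^rg$ for all $g$. In the basis of monomials in $z,w$, the entries of the matrix of $\theta D_0\theta^{-1}$ are polynomials in $x/u$ over $\Z$. Since $x^{r+1}=0$, it follows that $D$ maps $A[z,w]$ into itself. Hence $D$ acts on $T[z,w]/qT[z,w]$. If $z^ag=0$ in that module, then $u^rg=D(z^ag)=0$.
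\end{proof}

\begin{discussion}\label{process}
Let $V$ be an $n$-dimensional space of quadrics in $R$. We construct pairs $(W_j,L_j)$, where $L_j$ is a space of linear forms of dimension $\ell_j$ and $W_j\inc V\cap L_j^2$. We put $M_j=K[L_j]/(W_j)$. After adjoining variables to $R$ if necessary, we start with $W_0=0$ and any $L_0$ of dimension $16$.

Given $(W_j,L_j)$, choose a complement of $W_j$ in $V$. If it is regular modulo $W_jR$, we stop, and then
\begin{equation}\label{stop}
\pd_R(R/VR)\leq \ell_j+n-\dim W_j\leq (15/8)^{\,n-\dim W_j}\,\ell_j .
\end{equation}
Otherwise we choose a subspace $V'$ of the complement that is minimal irregular modulo $W_jR$. We put $W_{j+1}=W_j\oplus V'$ and $m=\dim V'$. If $m\geq2$, we take $L_{j+1}$ from Proposition~\ref{minimal}(a).

If $m=1$, then $V'$ is spanned by a zerodivisor $q$ on $R/W_jR$. Thus $q\in\fp R$ for some associated prime $\fp$ of $M_j$. We may write
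$$q=x_1y_1+\dots+x_gy_g+q',$$
where $q'\in L_j^2$, the $x_i$ are independent linear forms in $\fp$, and the $y_i$ are linear forms independent modulo $L_j$. Let $L_{j+1}$ be the span of $L_j$ and the $y_i$, and let $X_j$ be the span of the $x_i$. Then $\ell_{j+1}=\ell_j+\dim X_j\leq2\ell_j$. Let $T_j\inc M_j$ be the submodule of elements killed by a power of the ideal $(X_j)$. It is nonzero, because $X_j\inc\fp$.

We call step $j$ \emph{efficient} if $m=1$ and $\dim X_j>\frac78\ell_j$. For every other step,
\begin{equation}\label{ineff}
\ell_{j+1}\leq(15/8)^m\,\ell_j .
\end{equation}
This is clear if $m=1$. If $m\geq2$, then, because $\ell_j\geq16$,
$$\frac{\ell_{j+1}}{\ell_j}\leq 1+m+\frac3{16}\binom m2\leq 1+\frac78m+\frac{49}{64}\binom m2\leq\Bigl(\frac{15}8\Bigr)^m.$$
\end{discussion}

\begin{proposition}\label{runs}
A run of consecutive efficient steps that begins with step $i$ has length at most $2^{\,2^{\ell_i}+1}$.
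\end{proposition}

\begin{proof}
For an efficient step $j$, let $r_j$ be the least $r$ for which there is a subspace $Y\inc X_j$ with $\dim Y\geq\frac5{16}\ell_j$ and $u^rT_j=0$ for all $u\in Y$. Then $r_j\geq1$, since $T_j\neq0$.

Dub\'e's theorem \cite{Du} states that an ideal generated in degree at most $d$ in $\ell$ variables over a field has, for any monomial order, a Gr\"obner basis of degree at most $2(d^2/2+d)^{2^{\ell-1}}$. For $d=2$ this number is $\delta=2^{2^\ell+1}$. Apply it to $J=(W_i)\inc K[L_i]$, using the reverse lexicographic order in which a given nonzero $u\in X_i$ is the last variable. The ideal $J:u^\infty$ is generated by the elements of a homogeneous Gr\"obner basis, each divided by the largest possible power of $u$ (cf.\ \cite[Proposition 15.12]{Ei}). Hence $u^\delta T_i=0$, and $r_i\leq 2^{2^{\ell_i}+1}$.

It remains to prove that $r_{j+1}<r_j$ if steps $j$ and $j+1$ are both efficient. We use the notation of Discussion~\ref{process} for step $j$. No associated prime of $\overline M=M_j/T_j$ contains $X_j$, so $q$ is a nonzerodivisor on $\overline M[y]$. This gives an exact sequence
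$$0\to T_j[y]/qT_j[y]\to M_{j+1}\to\overline M[y]/q\overline M[y]\to0 .$$
The module on the right has projective dimension at most $\ell_j+1$, while $\dim X_{j+1}>\frac78\cdot\frac{15}8\ell_j>\ell_j+1$. Therefore none of its associated primes contains $X_{j+1}$, and
\begin{equation}\label{inside}
T_{j+1}\inc T_j[y]/qT_j[y].
\end{equation}

For $u=\sum c_ix_i\in X_j$, let $\partial_u$ be the $K[L_j]$-derivation $\sum c_i\,\partial/\partial y_i$. Then $\partial_uq=u$, and $u\mapsto\partial_u$ embeds $X_j$ in the dual of $L_{j+1}$. Let $Y$ be as in the definition of $r_j$, and let $u$ be \emph{any} nonzero element of $X_j$. The codimension of $X_{j+1}\cap\ker\partial_u$ in $L_{j+1}$ is less than
$$\tfrac18\ell_{j+1}+1\leq\tfrac14\ell_j+1\leq\tfrac5{16}\ell_j\leq\dim Y .$$
Hence there are $x\in Y$ and $z\in X_{j+1}$ with $\partial_xz=1$ and $\partial_uz=0$. Choose $w\in L_{j+1}$ with $\partial_xw=0$ and $\partial_uw=1$. Let $A\supseteq K[L_j]$ be generated by the elements of $L_{j+1}$ killed by both derivations. Then $K[L_{j+1}]=A[z,w]$. Since $q\in L_jL_{j+1}$, we have $q=xz+uw+c$ with $c\in A$.

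Now $x^{r_j}T_j=0$, and a power of $z$ kills $T_{j+1}$. By \eqref{inside} and Lemma~\ref{drop}, applied to $A\otimes_{K[L_j]}T_j$, we get $u^{r_j-1}T_{j+1}=0$. This holds in particular for all nonzero $u\in X_j\cap X_{j+1}$, and
$$\dim(X_j\cap X_{j+1})\geq\tfrac78\ell_j-\tfrac18\ell_{j+1}\geq\tfrac5{16}\ell_{j+1}.$$
Therefore $r_{j+1}\leq r_j-1$.
\end{proof}

\begin{theorem}\label{upper}
For every field $K$ we have $P_K(n)\leq 2^{\,n-\frac1{50}\log^*n+5}$.
\end{theorem}

\begin{proof}
We may assume that $K$ is algebraically closed. Since the bound increases with $n$, we may also assume that the quadrics span a space $V$ of dimension exactly $n$. Carry out the process of Discussion~\ref{process}, and let $n-b$ be the number of efficient steps. By \eqref{stop} and \eqref{ineff},
$$\pd_R(R/VR)\leq 16\cdot2^n(15/16)^b.$$

The efficient steps fall into at most $b+1$ maximal runs. Let $w_i$ be the total length of the first $i$ runs, and put $t_i=w_i+b+5$. When the next run begins we have $\dim W_j\leq w_i+b$, and so $\ell_j\leq2^{t_i-1}$. Proposition~\ref{runs} gives
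$$t_{i+1}\leq t_i+2^{\,2^{2^{t_i-1}}+1}\leq 2^{2^{2^{t_i}}}.$$
The first of the $t_i$ is $b+5$ and the last is $n+5$. Hence
$$\log^*n\leq3(b+1)+\log^*(b+5)\leq4b+6.$$
Since $\log_2(16/15)>\frac4{50}$, we obtain $(15/16)^b\leq2^{-(\log^*n-6)/50}$, and the result follows.
\end{proof}

\section{Basic results on cost and selectors}\label{cost}

\subsection*{Overview of the argument for the lower bound}

From now on $K$ is an arbitrary field. We look for modules, defined by few quadrics, that have a nonzero element killed by many variables. We work with a slightly stronger property, that of being a \emph{selector}. In this section we show that a selector on $N$ variables allows any system of $N^{1/4}$ quadratic equations in $N^{1/4}$ unknowns to be imposed with a bounded number of quadrics.

In \S\ref{double} we show that, if one starts with a suitable truncated polynomial ring, then $k$ further quadrics multiply the number of variables by about $2^k$ and produce a selector. As \S\ref{up} suggests, the truncation must be deep when $k$ is large. In \S\ref{machine} we show that these truncated rings, although enormous, are described by very small systems of equations. Thus a selector on $N$ variables, together with a bounded number of extra quadrics, supports $N^{1/12}$ doublings. The extra quadrics are then needed only $\log^*n$ times.

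\medskip

Polynomials are no longer assumed to be homogeneous.

\begin{definition}
A module over a polynomial ring $K[z]$ has \emph{cost at most $n$} if it is isomorphic to a $K[z]$-direct summand of some algebra $K[z,w]/(f_1,\dots,f_n)$. Here $w$ is a finite list of new variables, and every $f_i$ has degree at most $2$.
\end{definition}

The following two facts are immediate, and we use them without comment. A $K[z]$-direct summand of a $K[z,y]$-module of cost at most $n$ has cost at most $n$. If $M$ has cost at most $n$ over $K[z]$, and $f_1,\dots,f_r\in K[z,y]$ have degree at most $2$, then $M[y]/(f_1,\dots,f_r)M[y]$ has cost at most $n+r$ over $K[z,y]$.

\begin{definition}
A module $M$ over $K[g_1,\dots,g_N]$ is a \emph{selector} on $N$ variables if there are elements $s\neq0$ and $s_1,\dots,s_N$ of $M$ with $g_is_j=\delta_{ij}s$ for all $i,j$. For $m\geq1$, we let $\kappa(m)$ be the least cost of a selector on $2^m$ variables.
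\end{definition}

A selector remains a selector on any subset of its variables. Every module that contains a copy of $K[g]/(g_1^\rho,\dots,g_N^\rho)$, with $\rho\geq2$, is a selector. In particular, $\kappa(m)\leq2^m$.

\begin{lemma}\label{topd}
If $n\geq\kappa(m)$, then $P_K(n)\geq2^m$.
\end{lemma}

\begin{proof}
In a selector on $N=2^m\geq2$ variables we have $g_is=g_jg_is_j=0$, where $j$ is any index other than $i$. Hence some algebra $A=K[g,w]/(f_1,\dots,f_n)$, with $\deg f_i\leq2$, has an associated prime containing all the $g_i$. Thus $\pd A\geq N$. Let $I$ be generated by the quadratic forms $x_0^2f_i(g/x_0,w/x_0)$ in $R=K[x_0,g,w]$. Then $(R/I)_{x_0}\cong A[x_0^{\pm1}]$, and so $\pd(R/I)\geq N$.
\end{proof}

The next lemma abstracts the proof of \cite[Theorem 3.3]{Mc}.

\begin{lemma}\label{select}
Let $M$ be a selector over $K[g_1,\dots,g_N]$, let $A$ be a $K$-algebra, and let $f_{ij}\in A$ for $1\leq i\leq N$ and $1\leq j\leq r$. Put $F_j=\sum_ig_if_{ij}$. Then $A/(f_{ij})_{i,j}$ is an $A$-direct summand of $(M\otimes_KA)/(F_1,\dots,F_r)(M\otimes_KA)$.
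\end{lemma}

\begin{proof}
We have $F_j(s_i\otimes1)=s\otimes f_{ij}$. Hence $a\mapsto s\otimes a$ defines a map from the first module to the second. Choose a $K$-linear map $\epsilon:M\to K$ with $\epsilon(s)=1$. Then $v\otimes a\mapsto\epsilon(v)a$ induces a left inverse.
\end{proof}

\begin{proposition}\label{compress}
Let $N=2^m$, where $m$ exceeds a suitable absolute constant. Let $A$ be a $K$-algebra presented by at most $N^{1/4}$ variables, among them $\lambda,\mu,u$, and at most $N^{1/4}$ relations of degree at most $2$. Then
$$A'=A[x_0,\dots,x_{N-1}]\Big/\Bigl(u-\sum_{i<N}\lambda^i\mu^{2N-i}x_i\Bigr)$$
has cost at most $\kappa(m)+8$ as a module over $K[x_0,\dots,x_{N-1}]$.
\end{proposition}

\begin{proof}
By a \emph{block} we mean a list of at most $N$ polynomials $a_i+\alpha b_i+\beta c_i$, where $\alpha,\beta$ are two fixed variables and the $a_i,b_i,c_i$ have degree at most $1$. The quotient of a polynomial ring by two blocks has cost at most $\kappa(m)+6$. Indeed, by Lemma~\ref{select} it suffices to impose, for each block, the equation $\sum g_i(a_i+\alpha b_i+\beta c_i)=0$ on a selector. With two new variables $b,c$, this amounts to the three quadratic equations
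$$b=\sum g_ib_i,\qquad c=\sum g_ic_i,\qquad \sum g_ia_i+\alpha b+\beta c=0.$$
It is therefore enough to exhibit $A'$ as a $K[x]$-direct summand of an algebra presented by two blocks and two further relations of degree at most $2$.

Let $A''$ be obtained from $A[x]$ by adjoining variables $h_0,\dots,h_{N-1},v$ with the relations
$$h_0=\mu^N,\qquad u=h_0v,\qquad \mu h_{i+1}=\lambda h_i\ \ (0\leq i<N-1),\qquad v=\sum_i h_ix_i .$$
Put $e_i=h_i-\lambda^i\mu^{N-i}$. Then $e_0=0$ and $\mu e_{i+1}=\lambda e_i$, so that $\mu^Ne_i=0$ for all $i$. It follows that $A''=A'[e_1,\dots,e_{N-1}]/(\mu e_{i+1}-\lambda e_i)_i$. This algebra is graded by degree in the $e_i$, and $A'$ is its component of degree $0$.

The relation $h_0=\mu^N$ can be expressed by $m$ squarings. Thus $A''$ is presented by one block, the relation $v=\sum h_ix_i$, and relations $f_0,\dots,f_{S-1}$ of degree at most $2$ that involve only certain variables $z_1,\dots,z_S$. Here we may take $S\leq N^{1/4}+m+1$.

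The ring $K[\alpha,\beta]/(\alpha^S,\beta^S)$ is a selector when the $g_i$ act as the $S$ monomials of degree $S-1$. By Lemma~\ref{select}, $A''$ is a direct summand of the algebra obtained by adjoining $\alpha,\beta$ and replacing the relations $f_i$ with
$$\alpha^S,\qquad\beta^S,\qquad\sum_{i<S}\alpha^i\beta^{S-1-i}f_i .$$
Put $z_0=1$, and introduce variables $w_{a,b,l}$ standing for $\alpha^a\beta^bz_l$, where $0\leq a,b,l\leq S$. They are defined by
$$w_{0,0,l}=z_l,\qquad w_{a+1,0,l}=\alpha w_{a,0,l},\qquad w_{a,b+1,l}=\beta w_{a,b,l}.$$
These relations, together with $w_{S,0,0}=w_{0,S,0}=0$, form a second block, because $(S+1)^3+2\leq N$ when $m$ is large. The relation $\sum\alpha^i\beta^{S-1-i}f_i$ can now be written with degree at most $2$.
\end{proof}

\section{Doubling the number of variables with one quadric}\label{double}

There are two constructions, according to the characteristic.

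\subsection*{Small characteristic}

Call a module over $K[x_1,\dots,x_N]$ \emph{$\rho$-full} if it has an element whose annihilator is exactly $(x_1^\rho,\dots,x_N^\rho)$.

\begin{proposition}\label{frob}
Let $K$ have characteristic $p>0$, let $\rho$ be a power of $p$, and let $M$ be $p\rho$-full over $K[x_1,\dots,x_N]$. Put $q=\sum_{i=1}^Nx_iy_i$. Then $M[y]/qM[y]$ is $\rho$-full over the polynomial ring in the $2N-2$ variables $x_i,y_i$ with $i<N$.
\end{proposition}

\begin{proof}
Let $v\in M$ have annihilator $(x_1^{p\rho},\dots,x_N^{p\rho})$, and put $v'=(x_1\cdots x_N)^{(p-1)\rho}v$. Then $x_i^\rho v'=0$. Since $q^\rho=\sum x_l^\rho y_l^\rho$, we also have
$$y_i^\rho v'=q^\rho\, x_i^{(p-2)\rho}\prod_{l\neq i}x_l^{(p-1)\rho}\,v\in qM[y].$$
The quotient of a polynomial ring by the $\rho$th powers of its variables has a one-dimensional socle. So it remains only to show that $s=\prod_{i<N}(x_iy_i)^{\rho-1}v'$ is not in $qM[y]$. If it were, then
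$$q^{\rho-1}s=(y_1\cdots y_N)^{\rho-1}(x_1\cdots x_N)^{p\rho-1}v$$
would lie in $q^\rho M[y]\inc(y_1^\rho,\dots,y_N^\rho)M[y]$. This is false, since $(x_1\cdots x_N)^{p\rho-1}v\neq0$.
\end{proof}

\subsection*{Large characteristic and characteristic zero}

\begin{discussion}\label{chain}
Fix $N_0\geq1$. For $j\geq0$, put $N_j=2^jN_0$ and $S_j=K[t_a:0\leq a<N_j]$. We write $\fm$ for the homogeneous maximal ideal of $S_j$. For $j\geq1$, put
$$q_j=\sum_{a<N_{j-1}}t_a\,t_{a+N_{j-1}},\qquad \Delta_j=\sum_{a<N_{j-1}}\frac{\partial^2}{\partial t_a\,\partial t_{a+N_{j-1}}}.$$
If the characteristic is not $2$, we also put $q_0=\frac12\sum_{a<N_0}t_a^2$ and $\Delta_0=\frac12\sum_{a<N_0}\partial^2/\partial t_a^2$. Let
$$\Gamma_j=S_0[q_1,\dots,q_j]\inc S_j,\qquad T_{j,\rho}=S_j/(t_a^\rho:a<N_j).$$
Let $\cH^r$ be the space of $K$-linear maps $D:S_j\to S_j$ whose image lies in $\fm^r$. For an operator $G$ we write $(\ad G)D=GD-DG$.
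\end{discussion}

The next lemma says that an operator that nearly commutes with $\Gamma_j$ behaves like a highest weight vector in a finite-dimensional representation of the copy of $\mathfrak{sl}_2$ generated by $q_j$ and $\Delta_j$. The commutation relations used are the classical ones for the Lie algebra $\mathfrak{sp}_4$ dual to an orthogonal group \cite{Ho}.

\begin{lemma}\label{sl2}
Let $r\geq1$ and $\rho=3\cdot6^jr$, and let the characteristic of $K$ be $0$ or greater than $\rho$. Let $D:S_j\to S_j$ be $K$-linear and homogeneous of degree $e$, where $|e|<r$. Suppose that $(\ad g)D\in\cH^\rho$ for all $g\in\Gamma_j$. Then
$$(\ad\Delta_j)^mD\in\cH^r,\qquad\text{where } m=\max\{e+1,0\}.$$
\end{lemma}

\begin{proof}
Note that $m\leq r$ and that $\ad\Delta_j$ maps $\cH^c$ into $\cH^{c-2}$. We use induction on $j$. If $j=0$, then modulo $\cH^{3r}$ the map $D$ is multiplication by $D(1)$, which is $0$ or a form of degree $e$. The derivation $\ad\Delta_0$ satisfies $(\ad\Delta_0)^2t_a=0$, so its $m$th power kills this multiplication operator.

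Let $j\geq1$. Write $x_i$ for the variables of $S_{j-1}$ and $y_i$ for the others, so that $q_j=\sum x_iy_i$. There is an involution $i\mapsto i^*$ such that $q_{j-1}=\frac12\sum x_ix_{i^*}$ and $\Delta_{j-1}=\frac12\sum\partial_{x_i}\partial_{x_{i^*}}$. Put
\begin{gather*}
Q=\ad q_{j-1},\qquad\Lambda=\ad\Delta_{j-1},\qquad Q'=\ad q_j,\qquad\Lambda'=\ad\Delta_j,\\
E=\ad\sum y_i\partial_{x_{i^*}},\qquad F=\ad\sum x_{i^*}\partial_{y_i}.
\end{gather*}
The operators $Q,Q',E,F$ preserve each $\cH^c$, and
\begin{equation}\label{comm}
[\Lambda,Q']=E,\qquad[\Lambda,F]=\Lambda',\qquad[\Lambda,E]=[\Lambda,\Lambda']=[Q,F]=0 .
\end{equation}
On a map of bidegree $(a,b)$ with respect to $(x,y)$, the operator $[\Lambda,Q]$ acts as the scalar $a$ and $[E,F]$ acts as $b-a$. We call the integer $b-a$ the \emph{weight} of the map.

The algebra $\Gamma_j$ has bihomogeneous generators. We may therefore treat the bihomogeneous components of $D$ separately, and assume that $D$ has bidegree $(a,b)$ with $a+b=e$. If $a\geq3r$ or $b\geq3r$, then $D\in\cH^{3r}$ and we are done. So assume that $-4r<a,b<3r$.

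Write $D(gy^\gamma)=\sum_{\gamma'}D_{\gamma'\gamma}(g)y^{\gamma'}$ for $g\in S_{j-1}$. Each $D_{\gamma'\gamma}$ has degree $a$. If $|\gamma'|<4r$, then $D_{\gamma'\gamma}$ satisfies the hypothesis of the lemma with $j-1$ and $4r$ in place of $j$ and $r$, because $\rho-4r\geq3\cdot6^{j-1}\cdot4r$. By induction, $\Lambda^{\max\{a+1,0\}}D\in\cH^{4r}$. If $a<0$, we are done. So assume that $a\geq0$, and put $D'=\Lambda^aD$. Then $D'$ has bidegree $(-a,b)$ and weight $e$, and $\Lambda D'\in\cH^{4r}$. By \eqref{comm},
$$(a+1)ED'=\Lambda^{a+1}Q'D-Q'\Lambda D'\in\cH^{\rho-6r}+\cH^{4r}\inc\cH^{3r}.$$

We claim that $F^mD'\in\cH^{3r}$. The operators $E$ and $F$ act separately on the blocks of $D'$ that map forms of degree $c$ to forms of degree $c'$. Let $v$ be such a block, with $c'<3r$. Then $Ev=0$. Also $c<10r$, so the weights that occur in this block exceed $-13r$, and $F^{7r}v=0$. Let $l\leq 7r$ be least with $F^lv=0$. If $l>0$, then $0=EF^lv=l(e-l+1)F^{l-1}v$. Since $\rho\geq18r$, the hypothesis on the characteristic forces $l=e+1$. This proves the claim.

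Define $X_0=F^m$ and $X_{i+1}=[\Lambda,X_i]$. By \eqref{comm}, $X_i$ is an integer combination of words in which $F$ occurs $m-i$ times and $\Lambda'$ occurs $i$ times, and $X_m=m!\,\Lambda'^{\,m}$. In particular, $X_i\cH^c\inc\cH^{c-2i}$. From $X_{i+1}D'=\Lambda X_iD'-X_i\Lambda D'$ we get, by induction on $i$, that $X_iD'\in\cH^{3r-2i}$. Thus $D'$ lies in the space
$$\mathcal N=\{G:\ X_iG\in\cH^r\text{ for }0\leq i\leq m\},$$
which contains $\cH^{3r}$.

We have $[Q,X_0]=0$ and $[[\Lambda,Q],X_i]=(m-2i)X_i$. Hence $[Q,X_i]=-i(m-i+1)X_{i-1}$, and so $Q\mathcal N\inc\mathcal N$. Therefore $Q^a\Lambda^aD\in\mathcal N$. Finally,
$$Q\Lambda^lD=\Lambda^lQD-l(a-l+1)\Lambda^{l-1}D$$
and $QD\in\cH^\rho$, so that $Q^a\Lambda^aD\equiv(-1)^a(a!)^2D$ modulo $\cH^{\rho-2a}\inc\cH^{3r}$. Thus $D\in\mathcal N$, and in particular $m!\,\Lambda'^{\,m}D\in\cH^r$.
\end{proof}

\begin{corollary}\label{large}
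Let $k\geq1$ and $\rho=3\cdot6^k$, and let the characteristic of $K$ be $0$ or greater than $\rho$. Then $T_{k,\rho}\otimes_{\Gamma_k}S_k$, with $S_k$ acting on the second factor, is a selector on $N_k$ variables.
\end{corollary}

\begin{proof}
Write $T,S,\Gamma,\Delta$ for $T_{k,\rho},S_k,\Gamma_k,\Delta_k$. The ring $T$ is Artinian and Gorenstein, so we may replace it by its $K$-dual $T^*$, which contains $(S/\fm^\rho)^*$. Define $\epsilon,\delta\in(S/\fm^\rho)^*$ by $\epsilon(g)=g(0)$ and $\delta(g)=(\Delta g)(0)$. We claim that
\begin{equation}\label{key}
\delta\otimes g=(\Delta g)\,\epsilon\otimes1\qquad\text{for every quadratic form } g\in S.
\end{equation}
It suffices to check this in $(S/\fm^\rho)^*\otimes_\Gamma S$. Every $K$-linear functional on that space has the form $\psi\otimes g\mapsto\psi(D(g))$, where $D:S\to S/\fm^\rho$ is $\Gamma$-linear. Let $D_0$ be the component of $D$ of degree $0$, regarded as an endomorphism of $S$ that vanishes in degrees $\geq\rho$. The values of the functional on the two sides of \eqref{key} are the scalars $\Delta D_0(g)$ and $D_0(\Delta g)$. They are equal by Lemma~\ref{sl2}, with $r=1$ and $e=0$. This proves the claim.

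The element $s=\epsilon\otimes1$ is nonzero, since multiplication $T^*\otimes_\Gamma S\to T^*$ sends it to $\epsilon$. Put $s_b=\delta\otimes\partial q_k/\partial t_b$. By \eqref{key}, $t_as_b$ equals $s$ if $a=b$ and $0$ otherwise.
\end{proof}

\section{The cost of a truncated polynomial ring}\label{machine}

The dimension of $T_{k,\rho}$ is doubly exponential in $k$. To describe this ring by a small system of equations, we store the index of a basis element in an exponent and let the relations carry out a computation. Both the simulation of a machine by pairs of complementary counters and the squaring device of the next lemma are due to Mayr and Meyer \cite{MM}; see also \cite{BS}. We need a version that produces direct summands.

\begin{lemma}\label{square}
Let $M$ be a module over a commutative ring $A$. Let $e\geq1$, and let $b_i\in A$ and $\sigma_i,\tau_i\in M$ for $1\leq i\leq d$. Adjoin variables $c_1,\dots,c_d,y_1,\dots,y_4$ to $A$, adjoin free generators $\xi,\xi',\xi'',\eta$ to $M[c,y]$, and let $M'$ be the quotient by the relations
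\begin{gather*}
\sigma_i=c_i\xi',\qquad\tau_i=c_i\xi'',\qquad c_iy_2\eta=c_ib_iy_3\eta\qquad(1\leq i\leq d),\\
\xi'=y_1^e\xi,\qquad\xi''=y_4^e\xi,\qquad y_1\xi=y_2^e\eta,\qquad y_4\xi=y_3^e\eta .
\end{gather*}
Then $M/\sum_iA(\sigma_i-b_i^{e^2}\tau_i)$ is an $A$-direct summand of $M'$.
\end{lemma}

\begin{proof}
Eliminate $\xi'$ and $\xi''$. Grade by $\Z^3$, placing $A$ and $M$ in degree $0$ and putting
\begin{gather*}
\deg c_i=(1,0,0),\quad\deg y_1=\deg y_4=(0,1,0),\quad\deg y_2=\deg y_3=(0,0,1),\\
\deg\xi=-(1,e,0),\qquad\deg\eta=-(1,e-1,e).
\end{gather*}
All the relations are homogeneous. The component of $M'$ of degree $0$ is generated over $A$ by $M$ and the elements
\begin{align*}
\xi_{i,a}&=c_iy_1^{e-a}y_4^a\,\xi&&(0\leq a\leq e),\\
\eta_{i,a,l}&=c_iy_1^{e-1-a}y_4^ay_2^{e-l}y_3^l\,\eta&&(0\leq a<e,\ 0\leq l\leq e).
\end{align*}
Its defining relations are
$$\sigma_i=\xi_{i,0},\quad\xi_{i,a}=\eta_{i,a,0},\quad\eta_{i,a,l}=b_i\eta_{i,a,l+1},\quad\eta_{i,a,e}=\xi_{i,a+1},\quad\xi_{i,e}=\tau_i .$$
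For each $i$ these form a single chain from $\sigma_i$ to $\tau_i$. Eliminating the intermediate generators leaves exactly the relation $\sigma_i=b_i^{e^2}\tau_i$.
\end{proof}

Recall from \cite{Mi} that a \emph{counter machine} has finitely many counters, each holding a nonnegative integer, and finitely many states, among them an initial state $\sigma_0$ and a halting state $\omega$. Every state $\sigma\neq\omega$ carries one instruction, of one of two types:
\begin{enumerate}[(i)]
\item add $1$ to counter $l$ and go to the state $\sigma'$;
\item if counter $l$ is $0$, go to $\sigma'$, and otherwise subtract $1$ from it and go to $\sigma''$.
\end{enumerate}
A \emph{configuration} consists of a state and a value for each counter.

\begin{theorem}\label{cheap}
Let $N=2^m$, where $m$ exceeds a suitable absolute constant, and take $N_0=N/2$ in Discussion~\ref{chain}. Let $k\geq0$ and $\rho\geq2$ satisfy $k\leq N^{1/5}$ and $\log_2\rho\leq N^{1/5}$. Let $\phi:K[x_0,\dots,x_{N-1}]\to S_k$ send the variables, in order, to
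$$t_0,\ \dots,\ t_{N_0-1},\ q_1,\ \dots,\ q_k,\ 0,\ \dots,\ 0.$$
Then $T_{k,\rho}$, regarded as a $K[x]$-module through $\phi$, has cost at most $\kappa(m)+8$.
\end{theorem}

\begin{proof}
Put $s=m+k+\lceil\log_2\rho\rceil$, $e=2^{2^s}$ and $D=\rho^{N_k}$. Then $s=O(N^{1/5})$, $N_k\leq 2^s$ and $D^2\leq e$. All implied constants in this proof are absolute.

\smallskip
\emph{Step 1: a presentation.} Number the monomials of $T=T_{k,\rho}$ by putting $[1+\sum_a\gamma_a\rho^a]=t^\gamma$, where $0\leq\gamma_a<\rho$, and put $[0]=0$. Write $\phi(x_i)=\sum_{0\leq b<2^s}\phi_{i,b}$, listing the monomials of $\phi(x_i)$ in their natural order and then padding with zeros. Define a function $F$ of three nonnegative integers as follows. For $i<N$, $v\leq D$ and $0\leq b<2^s$, let
$$F(i,i,v)=v,\qquad[F(N+b,i,v)]=\phi_{i,b}\,[v].$$
Let $F=0$ in all other cases. As a $K[x]$-module, $T$ is presented by the generators $[v]$ for $0\leq v\leq D$, the relation $[0]=0$, and the relations
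\begin{equation}\label{pres}
\sum_{a<N}x_a[F(a,i,v)]-\sum_{b<2^s}[F(N+b,i,v)]=0\qquad(0\leq i,v\leq e).
\end{equation}
Indeed, those relations \eqref{pres} that are not trivial record the action of each $x_i$ on each element of a $K$-basis.

\smallskip
\emph{Step 2: a machine.} To evaluate $F(a,i,v)$, one compares the inputs with certain integers not exceeding $D^2$ and reads at most two digits of $v-1$ in base $\rho$. If these digits are less than $\rho-1$, one adds the corresponding powers of $\rho$ to $v$. The usual loops for copying, comparing, adding, multiplying, dividing and taking powers never store a number larger than their arguments and results. The constants $N,k,\rho$ can be built from their binary digits using $O(s)$ states.

Put $e_0=2N+2^s\leq e$, and put $e_l=e$ for $l\geq1$. Call a configuration \emph{admissible} if counter $l$ is at most $e_l$ for every $l$. By the preceding paragraph, there is a machine with $O(1)$ counters and $O(s)$ states that has the following property. If it is started in any admissible configuration with state $\sigma_0$ and with $a,i,v$ in counters $0,1,2$, then it passes only through admissible configurations, and it halts with $F(a,i,v)$ in counter $1$ and $0$ in every other counter. (It begins by clearing its remaining counters, and it never adds to counter $0$.)

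\smallskip
\emph{Step 3: a module.} Take two variables $\lambda_l,\mu_l$ for each counter, and write $\lambda,\mu$ for $\lambda_0,\mu_0$. Put
$$u=\sum_{a<N}\lambda^a\mu^{2N-a}x_a,\qquad U=\mu^{2^s}u-\lambda^N\mu^{N+1}\prod_{0\leq j<s}(\lambda^{2^j}+\mu^{2^j}),$$
so that
$$U=\sum_{a<N}\lambda^a\mu^{e_0-a}x_a-\sum_{b<2^s}\lambda^{N+b}\mu^{e_0-N-b}.$$
Let $M$ be the module over $K[x][\lambda_l,\mu_l]_l$ that is generated by the states, with the following relations:
\begin{align*}
&\mu_l\sigma=\lambda_l\sigma'&&\text{for each instruction of type (i),}\\
&\lambda_l\sigma=\mu_l\sigma'',\quad\mu_l^{e_l}(\sigma-\sigma')=0&&\text{for each instruction of type (ii),}\\
&U\sigma_0=0,\quad\mu_1^e\,\omega=0 .
\end{align*}
These are homogeneous in each pair $\lambda_l,\mu_l$. Let $M^\circ$ be the component that has degree $e_l$ in the $l$th pair for every $l$. It is a $K[x]$-direct summand of $M$. Its generators $\prod_l\lambda_l^{c_l}\mu_l^{e_l-c_l}\sigma$ correspond to the admissible configurations.

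In $M^\circ$, the relations that come from instructions identify each configuration with its successor, when it has an admissible successor. Modulo these relations alone, we get the free $K[x]$-module on the connected components of the successor graph. Since a configuration has at most one successor, distinct halting configurations lie in distinct components. For $v\leq D$, identify $[v]$ with the component of the halting configuration that has $v$ in counter $1$ and $0$ elsewhere. By Step~2, the multiples of $U\sigma_0$ give exactly the relations \eqref{pres}. The multiples of $\mu_1^e\omega$ kill $[0]$, along with some components that are not among the $[v]$. Hence $M^\circ$ is the direct sum of $T$ and a free module.

\smallskip
\emph{Step 4: few equations.} There are $O(s)$ relations of $M$ in which the exponent $e$ appears. Each has the form $\sigma=b^e\tau$, with $\sigma=0$. Lemma~\ref{square} trades them for $O(s)$ relations of bounded degree and four relations of the form $\sigma=b^{\sqrt e}\tau$. We apply the lemma $s-1$ more times, each time to four relations, until the exponent is $2$. The resulting module $\widetilde M$ has $M$, and hence $T$, as a $K[x]$-direct summand.

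The presentation of $\widetilde M$ has $O(s)$ generators and $O(s)$ relations, and it involves $O(s)$ variables other than the $x_a$. Each relation has a bounded number of terms. Each coefficient is, up to sign, a monomial of bounded degree, or $\mu^{e_0}$, or $U$. The last two can be computed from $\lambda,\mu,u$ with $O(s)$ additions and multiplications.

Now $\widetilde M$ is a direct summand of its symmetric algebra. Introduce a variable for $u$ and for each intermediate sum and product. This presents the symmetric algebra in the form $A'$ of Proposition~\ref{compress}, where $A$ has $O(s)$ variables and $O(s)$ relations of degree at most $2$. Since $s=O(N^{1/5})$, that proposition applies when $m$ is large.
\end{proof}

\section{The lower bound for projective dimension}\label{low}

\begin{proposition}\label{recur}
There is an absolute constant $m_0$ such that, over every field,
$$\kappa(m+k)\leq\kappa(m)+k+10\qquad\text{whenever } m\geq m_0\text{ and } 0\leq k\leq2^{m/12}.$$
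\end{proposition}

\begin{proof}
Put $N=2^m$, $h=k+2$ and $\rho=3\cdot6^h$.

Suppose first that the characteristic is $0$ or greater than $\rho$. For large $m$, Theorem~\ref{cheap} shows that $T=T_{h,\rho}$ has cost at most $\kappa(m)+8$ over $K[x]$. Adjoin variables $y_a$ for $N_0\leq a<N_h$, and write $y_a=x_a$ for $a<N_0$. Then $T\otimes_{\Gamma_h}S_h$ is the quotient of $T[y_{N_0},\dots,y_{N_h-1}]$ by the $h$ polynomials
$$q_j(y)-x_{N_0+j-1}\qquad(1\leq j\leq h),$$
which have degree $2$. By Corollary~\ref{large}, this module is a selector on $N_h\geq2^{m+k}$ variables. Its cost is at most $\kappa(m)+8+h$.

Suppose instead that the characteristic is $p$, where $0<p\leq\rho$. Then $\log_2p^{h+1}=O(h^2)=O(N^{1/6})$. For large $m$, Theorem~\ref{cheap} therefore applies to $T_{0,p^{h+1}}$, which is $p^{h+1}$-full on $N/2$ variables. Apply Proposition~\ref{frob} $h$ times. The result is a $p$-full module on $2^h(N/2-2)+2\geq2^{m+k}$ variables. It is a selector, and its cost is again at most $\kappa(m)+8+h$.
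\end{proof}

\begin{theorem}\label{lower}
There is an absolute constant $C$ such that $P_K(n)\geq2^{\,n-10\log^*n-C}$ for every field $K$ and every $n\geq1$.
\end{theorem}

\begin{proof}
Put $\psi(m)=\lceil12\log_2m\rceil$. Choose an absolute constant $m_1\geq24\cdot32$ such that $m_0\leq\psi(m)<m$ for all $m\geq m_1$. For such $m$, Proposition~\ref{recur} gives
$$\kappa(m)-m\leq\kappa(\psi(m))-\psi(m)+10 .$$
If $m\leq24t$ and $t\geq32$, then $\psi(m)\leq24\log_2t$. Hence at most $\log^*m$ applications of $\psi$ bring $m$ below $m_1$. Since $\kappa(m)\leq2^{m_1}$ for $m<m_1$, it follows that
$$\kappa(m)\leq m+10\log^*m+C\qquad\text{for all } m\geq1,$$
where $C=2^{m_1}$. Given $n$, put $m=n-10\log^*n-C$. If $m\leq0$, there is nothing to prove. Otherwise $\kappa(m)\leq n$, and Lemma~\ref{topd} gives $P_K(n)\geq2^m$.
\end{proof}

Theorems~\ref{upper} and~\ref{lower} together prove Theorem~\ref{main}.

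\section{Questions}\label{qu}

We have made no effort to optimize the coefficients $\frac1{50}$ and $10$ in Theorem~\ref{main}.

\begin{question}
Does $(n-\log_2P_K(n))/\log^*n$ have a limit as $n\to\infty$? If so, does the limit depend on the characteristic of $K$?
\end{question}

The bounds of \cite{AH3} also cover subalgebras whose generators define rings satisfying the Serre condition R$_\eta$. We have treated only regular sequences.

\begin{question}
What is the exact analogue of Theorem~\ref{mainB} for R$_\eta$-sequences?
\end{question}

\end{document}
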